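\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ques}[prop]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\vol}{{\rm vol}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Non-cylindrical steady solitons and $\kappa$-solutions]{Non-cylindrical steady Ricci solitons and $\kappa$-solutions with positive curvature operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53E20; Secondary: 53C25, 53C35}
\keywords{Ricci flow, Ricci soliton, $\kappa$-solution, asymptotic shrinker}

\begin{abstract}
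We construct $\kappa$-noncollapsed steady gradient Ricci solitons, and compact ancient Ricci flows, with positive curvature operator whose asymptotic shrinker is a Euclidean space times any given product of two or more spheres. They are asymptotic to prescribed simplicial cones and simplices. Conversely, we prove that products of spheres are the only compact factors which can occur.
\end{abstract}

\maketitle

\section{Introduction}

Singularities of the Ricci flow are modeled on noncollapsed ancient solutions, and a basic problem is to find the positively curved ones. A \emph{$\kappa$-solution} is a complete non-flat ancient Ricci flow which has bounded nonnegative curvature operator and is $\kappa$-noncollapsed at all scales \cite{Pe}. Brendle confirmed Perelman's prediction that the Bryant soliton is the only steady soliton of this kind in dimension three \cite{Br1}. Deng and Zhu conjectured the same in every dimension when the curvature operator is positive, and they proved it when the scalar curvature decays at least linearly \cite{DZ}. Their method is to show that the soliton is a round cylinder at infinity, so that \cite{Br2} applies.

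Without the decay assumption the conjecture fails, by the examples of Lai \cite{La}; further examples are given in \cite{LP, CLL}. Cylinders have nevertheless remained the basis of the theory. Every $\kappa$-solution has an asymptotic shrinker (see Section 2), and we call the solution \emph{cylindrical} if this shrinker is covered by $\R^k\times\Sp^{n-k}$ for some $k\ge0$. The uniqueness theorems of \cite{Br3, BN, BDNS} concern cylindrical solutions. So do the ovals of Haslhofer \cite{Ha}, the recent work of Deng \cite{De} and Fang \cite{F1,F2} on the classification of $4$-dimensional steady solitons, and the asymptotic theory of Bamler and Lai in all dimensions \cite{BL}. As far as we know, every $\kappa$-solution with positive curvature operator whose asymptotic shrinker has been determined is cylindrical. Whether this theory can lead to a full classification depends on

\begin{ques}\label{question}
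Is every $\kappa$-solution with positive curvature operator cylindrical? If not, which compact factors can its asymptotic shrinker have?
\end{ques}

In this paper, we answer both parts. The new solutions are indexed by the following objects.

\begin{defi}
A finite family of vectors $b_i\in\R^k$ is called admissible if $\la b_i,b_j\ra\le0$ for $i\ne j$, and if it cannot be divided into two nonempty mutually orthogonal subfamilies.

(i) An admissible cone is a set $\mathcal C=\{x\,|\,\la b_i,x\ra\ge0,\ 1\le i\le k\}$, where $b_1,\dots,b_k$ is an admissible basis of $\R^k$.

(ii) An admissible simplex is a bounded set $P=\{x\,|\,\la b_i,x\ra\ge-1,\ 0\le i\le k\}$, where $b_0,\dots,b_k\in\R^k$ is admissible.
\end{defi}

Thus $\mathcal C$ is any simplicial cone with dihedral angles at most $\pi/2$ which is not an orthogonal product. Likewise $P$ is any simplex with dihedral angles at most $\pi/2$, with any interior point as the origin. We write points of $\prod_i\R^{m_i+1}$ as $(y_i)$, and we put $\Gamma=\bigcup_i\{y_i=0\}$. Our main result is

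\begin{theo}\label{steady}
Let $\mathcal C\subset\R^k$ be an admissible cone, let $m_1,\dots,m_k\ge2$ and $n=k+\sum m_i$. Then $\R^n=\prod\R^{m_i+1}$ carries a complete, $\prod O(m_i+1)$-invariant, $\kappa$-noncollapsed steady gradient Ricci soliton with positive curvature operator such that:
\begin{enumerate}
\item every asymptotic shrinker is $\R^k\times\Sp^{m_1}\times\dots\times\Sp^{m_k}$;
\item the asymptotic cone is isometric to $\mathcal C$;
\item if $\rho$ denotes the distance from $\Gamma$, then the scalar curvature satisfies
\begin{align}\label{decay}
\frac{C^{-1}}{1+\rho}\le R\le\frac{C}{1+\rho}.
\end{align}
\end{enumerate}
\end{theo}

For $k=1$ this is the Bryant soliton, and (\ref{decay}) is the decay condition of \cite{DZ}. For $k\ge2$ the set $\Gamma$ is unbounded, so $R$ does not tend to zero at infinity. The first case is a family on $\R^6$ asymptotic to planar sectors of every angle in $(0,\pi/2)$. The $O(p)\times O(q)$-invariant solitons of Lavoyer and Peachey \cite{LP} have the same symmetry as our case $k=2$. They are specified by the curvature at the tip, and we do not know whether any of them occurs in Theorem \ref{steady}.

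We obtain the solitons as backward limits of the following compact solutions.

\begin{theo}\label{compact}
Let $P\subset\R^k$, $k\ge1$, be an admissible simplex, let $m_0,\dots,m_k\ge2$ and $n=k+\sum m_i$. Then $\Sp^n\subset\prod\R^{m_i+1}$ carries a $\prod O(m_i+1)$-invariant $\kappa$-solution $g(t)$, $t\le-t_0<0$, with positive curvature operator such that:
\begin{enumerate}
\item every asymptotic shrinker is $\R^k\times\Sp^{m_0}\times\dots\times\Sp^{m_k}$;
\item $d_{GH}\big((\Sp^n,g(t)),\,|t|P\big)\le C|t|^{2/3}$;
\item (\ref{decay}) holds at each time, with $C$ independent of $t$.
\end{enumerate}
\end{theo}

In both theorems the solution determines the Gram matrix of the $b_i$ up to reordering (Remark \ref{gram}). Hence, modulo scaling, the two families have $\frac{k(k+1)}2-1$ and $\frac{k(k+3)}2-1$ parameters. For example, there is a one-parameter family on $\Sp^5$ with asymptotic shrinker $\R\times\Sp^2\times\Sp^2$. These $O(3)\times O(3)$-invariant solutions are neither cylindrical nor products, so a third case has to be added to the alternative stated in \cite[Theorem 1.4]{DDSZ}. The sharp asymptotics in that paper assume a cylindrical shrinker and do not conflict with our result.

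A general $\kappa$-solution can have any symmetric space of compact type as a factor of its asymptotic shrinker. When the curvature operator is positive we prove, without any symmetry assumption, the converse to Theorem \ref{steady}.

\begin{theo}\label{converse}
The universal cover of any asymptotic shrinker of a $\kappa$-solution with positive curvature operator is a product of round spheres and a Euclidean space.
\end{theo}

Therefore \emph{the compact factors in Question \ref{question} are exactly the products of spheres}. Moreover, non-cylindrical solutions exist exactly in dimensions $n\ge5$. Indeed, for $n\le4$ the only candidate is $\Sp^2\times\Sp^2$. It would cover the manifold itself, which is impossible by \cite{BW}.

As in Perelman's construction of the ancient oval \cite{Pe2}, we take a limit of older and older flows. Our initial metrics are induced on intersections of paraboloids, analogous to the moment-angle manifolds of toric topology \cite{BP}. The angle condition on $P$ makes their curvature operator positive. The main step is to show that the flow remembers $P$ for an arbitrarily long time. We evolve the linear functions on $\R^k$ by the heat equation and trap their Hessians between $-\Ric$ and $\Ric$. This gives a substitute for the soliton identity $R+|\nabla f|^2=1$. The use of $\Ric$ as a barrier for the Lichnerowicz equation is taken from \cite{Br2}, and Bryant profiles are used as barriers in \cite{Br3}. Polytopes also appear as backward limits of collapsed ancient mean curvature flows in the work of Bourni, Langford and Tinaglia \cite{BLT}.

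Section 2 collects the tools. The approximating flows are estimated in Sections 3 and 4, and Theorems \ref{compact} and \ref{steady} are proved in Section 5. Theorem \ref{converse} follows from a local Bochner argument in Section 6.

\section{Preliminary results}

Let $(M^n,g(t))$ be a $\kappa$-solution with a base point at time $t_*$. Let $\tau_j\to\infty$, and let $q_j$ have reduced distance $\ell(q_j,\tau_j)\le n/2$. By \cite[11.2]{Pe}, a subsequence of $(M,\tau_j^{-1}g(t_*-\tau_j),q_j)$ converges smoothly to a non-flat gradient shrinking soliton. Any such limit is called an \emph{asymptotic shrinker}. For a steady soliton we use the Ricci flow which it generates.

The next lemma is \cite[Corollary 11.6(b)]{Pe} combined with the Bishop--Gromov inequality.

\begin{lem}\label{perelman}
Consider a Ricci flow with $\Rm\ge0$ on $M^n\times[t-r^2,t]$, where $M$ is closed. If $\vol B(p,r)\ge vr^n$ at time $t$, then $R(\cdot,t)\le C(n,v,A)r^{-2}$ on $B(p,Ar)$ for every $A>0$.
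\end{lem}

For a complete flow with bounded $\Rm\ge0$ which starts at time $a$, Hamilton's Harnack inequality \cite{H2} gives
\begin{align}\label{harnack}
R(p,t_1)\le\frac{t_2-a}{t_1-a}\exp\Big(\frac{d_{t_1}^2(p,z)}{2(t_2-t_1)}\Big)R(z,t_2),\quad a<t_1<t_2.
\end{align}
For an ancient flow the first factor is replaced by $1$.

Now let $G=\prod_{i=0}^kO(m_i+1)$ act on $M=\Sp^n\subset\prod\R^{m_i+1}$. By Schur's lemma, a $G$-invariant metric has the form
$$g=g_B+\sum u_i^2g_{\Sp^{m_i}}\quad\text{on }M\setminus\Gamma=B^k\times\prod\Sp^{m_i},$$
where $u_i$ is a function on $B$. Let $V_i$ be the tangent space to $\Sp^{m_i}$, and call vectors tangent to $B$ horizontal. The function $u_i^2$ is a multiple of the sum of the squared lengths of the Killing fields generating $O(m_i+1)$. So it is smooth on $M$, and it vanishes exactly on $\{y_i=0\}$.

A plane in $V_i$ has curvature $(1-|\nabla u_i|^2)/u_i^2$. The plane spanned by a unit horizontal vector $\xi$ and a vector in $V_i$ has curvature $-\nabla^2u_i(\xi,\xi)/u_i$. Hence, if the sectional curvature is nonnegative, then $|\nabla u_i|\le1$ and $u_i$ is concave along horizontal geodesics. We write $\bar d(p,p')$ for the distance between the orbits of $p$ and $p'$. If $p\notin\Gamma$, then the interior of a geodesic realizing $\bar d(p,p')$ is horizontal and avoids $\Gamma$, because its isotropy groups are contained in those of its end points.

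The Ricci curvature on $V_i$ equals $(m_i-1)u_i^{-2}-\Delta\log u_i$. Put $\Box=\partial_t-\Delta$ and
$$w_i=\frac{u_i^2}{2(m_i-1)},\qquad S_i=\frac{2|\nabla u_i|^2}{m_i-1},\qquad\sigma=\min_iw_i.$$
Then under the Ricci flow
\begin{align}\label{evolution}
\Box u_i=-\frac{m_i-1+|\nabla u_i|^2}{u_i},\qquad\Box w_i=-1-S_i.
\end{align}
In particular, $S_i$ extends smoothly to $M$.

An $(m+1)$-dimensional Bryant soliton, $m\ge2$, can be written as $\Phi(u)^{-1}du^2+u^2g_{\Sp^m}$. It has positive curvature and opens like a paraboloid \cite[Chapter 1]{Ch}. Thus its profile $\Phi$ is smooth, even and positive, $\Phi(0)=1$, and $u^2\Phi(u)$ has a positive limit at infinity. It follows that
\begin{align}\label{profile}
(1+Cu^2)^{-1}\le\Phi(u)\le(1+cu^2)^{-1}
\end{align}
for some $c,C>0$. Scaling the soliton replaces $\Phi(u)$ by $\Phi(u/\mu)$.

\begin{lem}\label{barrier}
Let $\Phi$ be the profile of an $(m_i+1)$-dimensional Bryant soliton. Then the inequality $|\nabla u_i|^2\le\Phi(u_i)$ is preserved by any $G$-invariant Ricci flow on $M$ with nonnegative sectional curvature.
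\end{lem}

\begin{proof}
We drop the index $i$ and put $q=|\nabla u|^2$ and $D=q-\Phi(u)$. Since $q\le1$, we have $D\le0$ where $u=0$. Where $u>0$, (\ref{evolution}) gives
$$\Box q=-2|\nabla^2u|^2-\frac2u\la\nabla u,\nabla q\ra+\frac{2q(m-1+q)}{u^2}.$$
On $V_i$ we have $\nabla^2u=\frac qu g$. So $|\nabla^2u|^2\ge\frac{mq^2}{u^2}+\frac{|\nabla q|^2}{4q}$ if $q>0$. At a positive spatial maximum of $D$ we have $\nabla q=\Phi'\nabla u$, and therefore
$$\Box D\le E(q):=q\Phi''-\frac12\Phi'^2+\frac{m-1-q}{u}\Phi'+\frac{2(m-1)}{u^2}q(1-q).$$
On the Bryant soliton $D\equiv0$ and this computation is an equality, so $E(\Phi)=0$. Hence at such a maximum
$$\Box D\le E(q)-E(\Phi)\le\Big(\Phi''-\frac{\Phi'}u+2(m-1)\frac{1-\Phi}{u^2}\Big)D.$$
The coefficient is bounded when $u$ is bounded, and the maximum principle applies.
\end{proof}

\section{Gradient estimates for the approximating flows}

We fix the data of Theorem \ref{compact}. From now on $c$ and $C$ denote positive constants which depend only on these data. By parabolic rescaling we may assume that all $|b_i|\le1$. Since $P$ is a simplex, any $k$ of the $b_i$ are linearly independent, and
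$$\sum\lambda_ib_i=0\quad\text{for some }\lambda_i>0\text{ with }\sum\lambda_i=1.$$
For $T>0$, let $M_T\subset\R^k\times\prod\R^{m_i+1}$ be defined by the equations
$$F_i(x,y):=\frac{|y_i|^2}{2(m_i-1)}-\la b_i,x\ra=T,\quad0\le i\le k.$$
It is the graph of a smooth map $x=x(y)$ over the ellipsoid $\sum\frac{\lambda_i|y_i|^2}{2(m_i-1)}=T$. So we may identify it equivariantly with $M=\Sp^n$. For the induced metric, $u_i=|y_i|$ and $w_i=\la b_i,x\ra+T$.

\begin{lem}\label{initial}
$M_T$ has positive curvature operator. For a unit vector $v\in\R^k$, the function $X^v=\la v,x\ra$ on $M_T$ satisfies
\begin{align}\label{key}
-\Ric\le\nabla^2X^v\le\Ric,\qquad1-R\le|\nabla X^v|^2\le1.
\end{align}
Moreover, $|\nabla u_i|^2\le\big(1+u_i^2/(m_i-1)^2\big)^{-1}$.
\end{lem}

\begin{proof}
The Euclidean gradients $DF_i$ have the Gram matrix
$$a_{ij}=\la b_i,b_j\ra+\delta_{ij}|y_i|^2/(m_i-1)^2.$$
It is positive definite, because the kernel of $(\la b_i,b_j\ra)$ is spanned by $(\lambda_i)$ and some $y_i$ is nonzero. Write $(a_{ij})=s(I-N)$ with $s$ large. By admissibility, $N$ is an irreducible matrix with nonnegative entries, and its eigenvalues lie in $(0,1)$. So the inverse $(a^{ij})=s^{-1}\sum_{l\ge0}N^l$ has \emph{positive} entries.

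Let $A_i=|dy_i|^2/(m_i-1)\ge0$ be the restriction of $D^2F_i$ to $TM_T$. The second fundamental form is $-\sum a^{ij}A_i\,DF_j$, and the Gauss equation reads
$$\Rm=\sum a^{ij}A_i\wedge A_j.$$
Here $(A\wedge A')(\xi\wedge\eta)=\frac12(A\xi\wedge A'\eta+A'\xi\wedge A\eta)$, which is a nonnegative operator if $A,A'\ge0$. As $M_T$ is a graph over the ellipsoid, $\sum A_i>0$. Thus
$$\Rm\ge(\min a^{ij})\Big(\sum A_i\Big)\wedge\Big(\sum A_i\Big)>0.$$

It suffices to prove the remaining claims off $\Gamma$. For a unit vector $e\in V_j$ we have $A_ie=\delta_{ij}e/(m_j-1)$. So for a unit vector $\xi\perp e$, the plane $\xi\wedge e$ has curvature $\frac1{m_j-1}\sum_ia^{ij}A_i(\xi,\xi)$. Since $\dim(V_j\cap\xi^\perp)\ge m_j-1$ for every $\xi$, and $\tr A_i\ge1$, we obtain
$$\Ric\ge\sum_{i,j}a^{ij}A_i,\qquad R\ge\sum_{i,j}a^{ij}.$$
On the other hand,
$$\nabla^2X^v=\sum a^{ij}\la b_j,v\ra A_i,\qquad1-|\nabla X^v|^2=\sum a^{ij}\la b_i,v\ra\la b_j,v\ra.$$
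This proves (\ref{key}). The last claim follows from $g\ge du_i^2+|dx|^2\ge du_i^2+dw_i^2$.
\end{proof}

By \cite{BW}, the Ricci flow starting from $M_T$ has positive curvature operator and shrinks to a point. We translate time so that it is defined on $[-T',0)$. Let $X:M\times[-T',0)\to\R^k$ solve $\Box X=0$ with initial value $x$, and put $X^v=\la v,X\ra$. Both $g(t)$ and $X$ are $G$-invariant.

\begin{lem}\label{preserved}
The inequalities (\ref{key}) hold for all $t\in[-T',0)$. Moreover,
\begin{align}\label{gradient}
|\nabla w_i|\le C,\qquad S_i\le\frac C{1+w_i},\qquad R\ge\frac c{1+\sigma}.
\end{align}
\end{lem}

\begin{proof}
The tensors $\Ric\pm\nabla^2X^v$ solve the Lichnerowicz heat equation $\partial_th=\Delta_Lh$. Since the sectional curvature is nonnegative, this equation preserves $h\ge0$ by Hamilton's maximum principle for tensors. This gives the first part of (\ref{key}). The second part then follows from $\Box|\nabla X^v|^2=-2|\nabla^2X^v|^2\le0$ and
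$$\Box(R+|\nabla X^v|^2)=2\la\Ric-\nabla^2X^v,\Ric+\nabla^2X^v\ra\ge0.$$

By Lemma \ref{initial} and (\ref{profile}), the inequality of Lemma \ref{barrier} holds initially for a Bryant profile which does not depend on $T$. So $|\nabla u_i|^2\le(1+cu_i^2)^{-1}$ at all times. Together with $R\ge(1-|\nabla u_i|^2)/u_i^2$, this implies (\ref{gradient}).
\end{proof}

Next we show that the initial relation between $w_i$ and $X$ survives for the gradients. Let $W=\sum\lambda_iw_i$.

\begin{lem}\label{duhamel}
We have $T'\ge T/3$, and for all $t\in[-T',0)$,
\begin{align}
&|\nabla w_i-\nabla\la b_i,X\ra|\le C(1+w_i)^{-1/2},\label{link}\\
&\max W(\cdot,t)\ge|t|,\qquad\min W(\cdot,t)\le|t|+C\log(1+|t|).\label{clock}
\end{align}
\end{lem}

\begin{proof}
Let $\mathcal P_{s,t}$ be the solution operator of the heat equation from time $s$ to time $t$. By (\ref{evolution}) and (\ref{gradient}), there is a uniform $\alpha_0>0$ such that
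$$\Box e^{-\alpha w_i}\ge(\alpha-\alpha^2|\nabla w_i|^2)e^{-\alpha w_i}\ge\frac\alpha2e^{-\alpha w_i},\quad0<\alpha\le\alpha_0.$$
Hence $\mathcal P_{s,t}(e^{-\alpha w_i(s)})\le e^{-\alpha(w_i(t)+(t-s)/2)}$. For $z\ge0$, the integral $\int_0^{\alpha_0}\alpha e^{-\alpha z}d\alpha$ is comparable to $(1+z)^{-2}$. Integrating in $\alpha$ and using (\ref{gradient}), we get
\begin{align}\label{source}
\mathcal P_{s,t}(S_i^2)\le C(1+w_i(t)+t-s)^{-2}.
\end{align}
If $\Box U=0$, then $\Box(U^2+2(t-s)|\nabla U|^2)\le0$ for $t\ge s$. This gives the standard inequality $2(t-s)|\nabla\mathcal P_{s,t}S_i|^2\le\mathcal P_{s,t}(S_i^2)$.

The function $e_i=\la b_i,X\ra-w_i-t$ is constant at time $-T'$, and $\Box e_i=S_i$. By Duhamel's formula,
$$|\nabla e_i|\le\int_{-T'}^t|\nabla\mathcal P_{s,t}S_i|\,ds\le C\int_0^\infty\frac{d\tau}{\sqrt\tau\,(1+w_i+\tau)}\le\frac C{\sqrt{1+w_i}}.$$
This is (\ref{link}). Similarly, for $t<t_1<0$,
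$$\mathcal P_{t,t_1}W(t)=W(t_1)+t_1-t+\sum\lambda_i\int_t^{t_1}\mathcal P_{s,t_1}S_i\,ds.$$
The last term is nonnegative. It is at most $2|t|$ because $S_i\le2$, and at most $C\log(1+|t|)$ by (\ref{source}) and the Cauchy--Schwarz inequality. As $t_1\to0$, the diameter tends to zero and so $W(t_1)\to0$. This proves (\ref{clock}). Since $W(-T')\equiv T$, it also proves $T\le3T'$.
\end{proof}

\section{Curvature and diameter estimates}

In this section we work at a fixed time $t\in[-T'/2,-t_0]$. The large constants $L_0$ and $t_0$ are chosen in this order, and they do not depend on $T$. Put
$$\Omega_L=\{\sigma\ge L\},\qquad h=\max\sigma.$$
The function $\sqrt\sigma$ is $1$-Lipschitz and is concave along horizontal geodesics. Hence a shortest geodesic between two orbits in $\Omega_L$ stays in $\Omega_L$. In particular, $\Omega_L$ is connected.

For $p\notin\Gamma$ we consider the map
$$\Psi_p=\Big(X,\frac{y_0}{|y_0|},\dots,\frac{y_k}{|y_k|}\Big):M\setminus\Gamma\to\R^k\times\prod\Sp^{m_i},$$
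where the $i$-th sphere in the target is given the radius $u_i(p)$. On $V_i$, its differential multiplies lengths by $u_i(p)/u_i$. On the horizontal space its singular values lie in $[\sqrt{1-R},1]$ wherever $R<1$, by (\ref{key}).

\begin{lem}\label{bulk}
We have $h\ge c|t|$. Let $r(p)=\frac12\min\{\sigma(p),|t|\}^{1/2}$. Then
$$R(p)\le Cr(p)^{-2},\qquad\vol B(p,r(p))\ge c\,r(p)^n,\qquad\forall~p\in\Omega_{L_0}.$$
\end{lem}

\begin{proof}
Call $p\in\Omega_{L_0}$ good if $R\le\frac12$ on $B(p,r(p))$. This is a closed condition. Let $p$ be good and $r=r(p)$. On $B(p,r)$, all singular values of $d\Psi_p$ lie in $[\frac12,2]$. By lifting paths, we see that $\Psi_p(B(p,r))$ contains a ball of radius $r/2$. As $r\le u_i(p)$ for all $i$, it follows that $\vol B(p,r)\ge c(n)r^n$. Since $r^2\le|t|\le t+T'$, Lemma \ref{perelman} gives
$$R\le C(n)r^{-2}\quad\text{on }B(p,3r).$$
The right side is at most $\frac12$ if $L_0$ and $t_0$ are large. Then all points of $\Omega_{L_0}\cap B(p,r)$ are good. So the good points form an open and closed subset of $\Omega_{L_0}$, and it remains to find one.

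Since $\Box R\ge\frac2nR^2$ and the flow exists up to time $0$, there is a point $z$ with $R(z,t/2)\le n/|t|$. By (\ref{harnack}), $R(\cdot,t)\le C/|t|$ on $B(z,\sqrt{|t|})$. By (\ref{gradient}), $\sigma(z)\ge c|t|$ when $t_0$ is large. Thus $z$ lies in $\Omega_{L_0}$ and is good.
\end{proof}

Let $L_0\le L\le|t|^{2/3}$. Then $R\le C/L$ on $\Omega_L$. So (\ref{key}) and (\ref{link}) give
\begin{align}\label{gram-estimate}
|\la\nabla w_i,\nabla w_j\ra-\la b_i,b_j\ra|\le CL^{-1/2}\quad\text{on }\Omega_L.
\end{align}
For large $L_0$, it follows that for every proper subset $I\subset\{0,\dots,k\}$,
\begin{align}\label{independent}
\Big|\sum_{i\in I}s_i\nabla w_i\Big|\ge c\sum_{i\in I}|s_i|\quad\text{on }\Omega_{L_0},\quad\forall~s_i\in\R.
\end{align}
Let $p_t$ be a maximum point of $\sigma$. Then $w_i(p_t)=h$ for all $i$. Otherwise, by (\ref{independent}), we could increase simultaneously all those $w_i$ which equal $h$.

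\begin{lem}\label{distance}
Let $L_0\le L\le|t|^{2/3}$. Then the following hold.
\begin{enumerate}
\item For $p,p'\in\Omega_L$,
\begin{align*}
&(1-CL^{-1/2})\,\bar d(p,p')\le|X(p)-X(p')|\le\bar d(p,p'),\\
&|w_i(p)-w_i(p')-\la b_i,X(p)-X(p')\ra|\le CL^{-1/2}\,\bar d(p,p').
\end{align*}
\item $\bar d(p,p_t)\le Ch$ for all $p\in\Omega_L$.
\item Every point of $M$ lies within distance $CL$ of $\Omega_L$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\gamma\subset\Omega_L$ be a unit speed geodesic realizing $\bar d(p,p')$. We have $\Ric\le C/L$ along $\gamma$, and therefore
$$\int_\gamma\Ric(\gamma',\gamma')\le CL^{-1/2}.$$
This is clear if the length of $\gamma$ is at most $2\sqrt L$. Otherwise it follows from the second variation formula with a cutoff of width $\sqrt L$, as in \cite[8.3]{Pe} and \cite[Section 3]{DZ}. By (\ref{key}), $|(X\circ\gamma)''|\le\Ric(\gamma',\gamma')$. So the vector $(X\circ\gamma)'$ varies by at most $CL^{-1/2}$, while its length lies in $[1-C/L,1]$. This proves the first line. The second follows by integrating (\ref{link}) along $\gamma$.

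(2) Put $Y=X-X(p_t)$. Since $P$ is bounded, $\la b_i,Y(p)\ra\le-c|Y(p)|$ for some $i$. By (1),
$$0\le w_i(p)\le h-(c-CL^{-1/2})\,\bar d(p,p_t).$$
This gives (2) when $L_0$ is large.

(3) By (1), (2) and $\sum\lambda_ib_i=0$, we have $|W-h|\le ChL^{-1/2}$ on $\Omega_L$. So $W\ge h/2>L$ there. Let $p\notin\Omega_L$ and let $p'$ be a nearest point of $\Omega_L$. Then $I=\{i\,|\,w_i(p')=L\}$ is a proper subset, because $W(p')>L$.

Let $\xi$ be the unit initial vector of a shortest geodesic from $p'$ to $p$. By the first variation formula, $\la\xi,\eta\ra\le0$ whenever $\la\nabla w_i,\eta\ra>0$ for all $i\in I$. In view of (\ref{independent}), this means that
$$\xi=-\sum_{i\in I}s_i\nabla w_i,\qquad s_i\ge0,\qquad\sum s_i\le C.$$
As $|\xi|=1$, there is $i\in I$ with $\la\xi,\nabla w_i\ra\le-c$. Along the geodesic, $\sqrt{w_i}$ is nonnegative and concave. It starts at $\sqrt L$ with slope at most $-c/(2\sqrt L)$. So the length is at most $2L/c$.
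\end{proof}

\begin{prop}\label{uniform}
For $t\in[-T'/2,-t_0]$ the following hold, with constants independent of $t$ and $T$.
\begin{enumerate}
\item $w_i\le C|t|$ for all $i$, and $d_{GH}((M,g(t)),|t|P)\le C|t|^{2/3}$.
\item The functions $R^{-1}$, $1+\sigma$ and $1+\rho$ are comparable on $M$.
\item $\vol B(p,r)\ge cr^n$ whenever $r^2\le1+\sigma(p)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take $L=|t|^{2/3}$ in Lemma \ref{distance}. Since $Y$ and $w_i$ are uniformly Lipschitz, we get on all of $M$
$$|w_i-h-\la b_i,Y\ra|\le C(h|t|^{-1/3}+|t|^{2/3}).$$
The same bound holds for $|W-h|$. Comparing with (\ref{clock}), we find $\big|h-|t|\big|\le CL$. Hence $|Y|\le C|t|$ and
\begin{align}\label{affine}
\big|w_i-|t|-\la b_i,Y\ra\big|\le C_1L.
\end{align}
In particular $w_i\le C|t|$, so the orbits have diameter at most $C|t|^{1/2}$. By Lemma \ref{distance}, the map $Y$ changes distances in $M$ by at most $CL$. By (\ref{affine}), $Y(M)\subset(|t|+C_1L)P$.

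Let $P'$ be the interior of $(|t|-(C_1+1)L)P$. By (\ref{affine}), $Y(\{\sigma=L\})$ misses $P'$. Since $Y$ is a submersion on $\Omega_L$, the set $Y(\Omega_L)\cap P'$ is open and closed in $P'$. It contains $Y(p_t)=0$, so it equals $P'$. This proves (1).

(2), (3) As $\sigma\le C|t|$, Lemma \ref{bulk} gives $R\le C/(1+\sigma)$ on $\Omega_{L_0}$. By the Bishop--Gromov inequality it also gives (3) there. Any other point lies within distance $C$ of a point where $\sigma=L_0$. So both estimates extend to $M$, by the Bishop--Gromov inequality and Lemma \ref{perelman}. The bounds $R\ge c/(1+\sigma)$ and $\sigma\le C\rho$ follow from (\ref{gradient}).

Finally, let $p\in\Omega_{L_0}$ and $w_i(p)=\sigma(p)$. Then $|\nabla w_i|(p)\ge c$. By the concavity of $\sqrt{w_i}$, the geodesic in the direction $-\nabla w_i$ reaches $\Gamma$ within length $C\sigma(p)$. Using Lemma \ref{distance}(3) again, we get $\rho\le C(1+\sigma)$ on $M$.
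\end{proof}

\section{Proofs of Theorem \ref{compact} and Theorem \ref{steady}}

\begin{proof}[Proof of Theorem \ref{compact}]
Let $T\to\infty$, so that $T'\to\infty$. By Proposition \ref{uniform}, the flows on $[-T'/2,-t_0]$ have uniformly bounded curvature, their unit balls have volume at least $c$, and their diameter is at most $C|t|$. By \cite{H4}, a subsequence converges to an ancient flow $g(t)$, $t\le-t_0$, on $\Sp^n$ with bounded $\Rm\ge0$.

The generating Killing fields are bounded at each time, so we may assume that the $G$-actions converge smoothly. The limit action is conjugate to the linear one, since $C^1$-close actions of a compact group on a closed manifold are conjugate \cite{GK}. We have $|\nabla X^v|\le1$ and $|\partial_tX^v|\le R$. So the maps $X$ also subconverge smoothly after subtracting constants. After adjusting the constants, the limit satisfies (\ref{key}), (\ref{gradient}), (\ref{link}), (\ref{gram-estimate}), Lemma \ref{distance}(1),(3) and Proposition \ref{uniform}. This proves assertions (2) and (3) of the theorem.

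If $|\Rm|\le r^{-2}$ on $B(p,r)$, then $r^2\le C(1+\sigma(p))$ by (\ref{gradient}). So $\vol B(p,r)\ge\kappa r^n$ by Proposition \ref{uniform}(3). Thus $g(t)$ is a $\kappa$-solution.

Next we prove $\Rm>0$. By Hamilton's strong maximum principle \cite{H1}, there are arbitrarily negative times at which the image $\mathfrak h$ of $\Rm$ is a parallel bundle of Lie subalgebras of $\Lambda^2TM$. Since $\Rm>0$ is preserved, it suffices to show that $\mathfrak h=\Lambda^2TM$ at these times. We work on an open set where $\sigma$ is very large.

There $\Lambda^2V_i$ lies in an eigenspace of $\Rm$ with eigenvalue $(1-|\nabla u_i|^2)/u_i^2>0$, so $\Lambda^2V_i\subset\mathfrak h$. For orthonormal sections $e,e'$ of $V_i$,
$$\nabla_e(e\wedge e')\equiv-\nabla\log u_i\wedge e'\quad{\rm mod}\ \Lambda^2V_i.$$
Hence $\nabla w_i\wedge V_i\subset\mathfrak h$. For $e\in V_i$ and $e'\in V_j$ with $i\ne j$, we have
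$$[\nabla w_i\wedge e,\nabla w_j\wedge e']=\pm\la\nabla w_i,\nabla w_j\ra\,e\wedge e'.$$
By (\ref{gram-estimate}), $V_i\wedge V_j\subset\mathfrak h$ whenever $\la b_i,b_j\ra\ne0$. By admissibility these pairs form a connected graph, so $\Lambda^2V\subset\mathfrak h$ for $V=\bigoplus V_i$. It follows that $\nabla w_i\wedge V\subset\mathfrak h$ for all $i$. The $\nabla w_i$ span $V^\perp$, and $V^\perp\wedge V$ generates $\Lambda^2TM$. Hence $\Rm>0$.

It remains to prove (1). Let $q_j$ and $\tau_j$ define an asymptotic shrinker. At the corresponding times $R(q_j)\le C/\tau_j$. So by Proposition \ref{uniform},
\begin{align}\label{center}
c\tau_j\le w_i(q_j)\le C\tau_j\quad\text{for all }i\text{ and all large }j.
\end{align}
Fix $A>0$. Since $|\nabla w_i|\le C$, we have $u_i/u_i(q_j)\to1$ and $R\to0$ uniformly on $B(q_j,A\sqrt{\tau_j})$. Thus the singular values of $d\Psi_{q_j}$ tend to $1$ on this ball. Moreover, $\Psi_{q_j}$ is injective there by Lemma \ref{distance}(1), and its image contains the ball of radius $\frac A2\sqrt{\tau_j}$ about $\Psi_{q_j}(q_j)$. Hence the rescaled limit is $\R^k\times\prod\Sp^{m_i}$, where the radii are finite and positive by (\ref{center}).
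\end{proof}

\begin{proof}[Proof of Theorem \ref{steady}]
Define $b_0$ by $\la b_0,b_i\ra=-1$ for $1\le i\le k$. As in Lemma \ref{initial}, the inverse of the Gram matrix of $b_1,\dots,b_k$ has positive entries. So $-b_0$ is a positive combination of $b_1,\dots,b_k$, and $b_0,\dots,b_k$ define an admissible simplex. As before, we may assume that all $|b_i|\le1$ by scaling. Take $m_0=2$, and let $(\Sp^{n+2},\hat g(t))$ be the solution constructed above. We take a backward limit at a vertex of the simplex.

On $\{y_0\ne0\}=M'\times\Sp^2$ we have $\hat g=g'+u_0^2g_{\Sp^2}$. Let $o$ be a point with $y_1=\dots=y_k=0$. By (\ref{affine}), $\lambda_0w_0(o,t)=W(o,t)\to\infty$ as $t\to-\infty$. Choose $t_j\to-\infty$ such that $(\Sp^{n+2},\hat g(t_j+t),o)$ converges to a complete eternal flow with bounded curvature. Since $u_0\to\infty$ and $|\nabla\log u_0|\le C/w_0\to0$ on bounded sets, the limit is the product of a Ricci flow $(M^n,g(t),o)$ with a flat $\R^2$.

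The group $\prod_{i\ge1}O(m_i+1)$ acts on $M$. It fixes $o$ and acts on $T_oM$ in the standard way. The functions $w_1,\dots,w_k$, the map $X$ normalized by $X(o,t_j)=0$, and the warped product structure pass to the limit, where now $\sigma=\min_{i\ge1}w_i$. So do (\ref{key}), (\ref{gradient}), (\ref{link}) and Proposition \ref{uniform}(2),(3). The estimates (\ref{gram-estimate}) and Lemma \ref{distance}(1),(3) hold on $M$ for $i,j\ge1$ and for \emph{all} large $L$.

In particular, $M$ is noncompact and $\kappa$-noncollapsed, and (\ref{decay}) holds. As $b_1,\dots,b_k$ is an admissible basis, the argument above shows that $\Rm>0$. So $M$ is diffeomorphic to $\R^n$ by the Gromoll--Meyer theorem.

By (\ref{harnack}), $R_{\hat g}(o,t)$ is monotone in $t$. Hence $R_g(o,t)$ is a constant $R_0$. Applying (\ref{harnack}) to $g(t)$ with $z=o$ and $t_2\to\infty$, we get $R\le R_0$ everywhere. By \cite{H3}, a complete simply connected eternal solution with bounded positive curvature operator, whose scalar curvature attains its space-time maximum, is a steady gradient soliton. Thus $\Ric=\nabla^2f$ for $g=g(0)$. The identity $\nabla R=-2\Ric(\nabla f)$ shows that $f$ is invariant and that $\nabla f(o)=0$. Since $f$ is strictly convex, its gradient lines identify $M$ equivariantly with $T_oM=\prod\R^{m_i+1}$.

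For (1), we only need to check the upper bound in (\ref{center}). Let $(p,t_*)$ be the base point. Since $\Ric\ge0$, the bound on the reduced distance gives $d_{t_*}^2(p,q_j)\le2n\tau_j$. The curvature is bounded, so distances change at a bounded rate \cite[8.3]{Pe}. Hence $d_{t_*-\tau_j}(o,q_j)\le C\tau_j$ for large $j$. As $w_i(o)=0$ and $|\nabla w_i|\le C$, the bound follows.

For (2), apply Lemma \ref{distance}(1),(3) with $L=r^{2/3}$ and $r$ large. The orbits in $B(o,r)$ have diameter at most $C\sqrt r$. So on this ball $X$ changes distances by at most $Cr^{2/3}$, and $|w_i-\la b_i,X\ra|\le Cr^{2/3}$. Thus the rescalings of $X$ converge to an isometric embedding of the asymptotic cone into $\mathcal C$. To see that it is onto, let $v$ be an interior point of $\mathcal C$, and take $p\in\Omega_L$ with $L$ large depending on $v$. By (\ref{link}), every $w_i$ increases along the horizontal lift of the ray $s\mapsto X(p)+sv$. So the lift stays in $\Omega_L$ and exists for all $s\ge0$. Hence $v$ lies in the image of the embedding. The image is closed, so it equals $\mathcal C$.
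\end{proof}

\begin{rem}\label{gram}
In both theorems, near the points $q_j$ the distribution $V$ is the sum of the eigenspaces of the $n-k$ largest Ricci eigenvalues. Its leaves are the orbits, whose de Rham factors have dimensions $m_i$ and radii $u_i$. So the metric determines the pairs $(m_i,w_i)$ there, up to order. By (\ref{gram-estimate}), it determines the numbers $\la b_i,b_j\ra$.
\end{rem}

\section{Proof of Theorem \ref{converse}}

The theorem rests on a local statement which does not involve the flow.

\begin{prop}\label{local}
Let $Z^z$ be a simply connected irreducible compact symmetric space with $H^p(Z;\R)\ne0$ for some $0<p<z$. Let $D\subset\R^d$, $d\ge0$, be an open ball with any Riemannian metric. Then the product metric on $Z\times D$ is not a $C^\infty_{loc}$ limit of metrics with positive curvature operator.
\end{prop}

\begin{proof}
Suppose that there is such a sequence. We omit its index, and $o(\cdot)$ refers to the limit along it. We may assume that the coordinates on $D$ are orthonormal at the center $0$.

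\emph{Step 1.} For a small map $\phi:Z\to D$ with mean zero, let $\Sigma$ be its graph. Let $\nu_1,\dots,\nu_d$ be the frame obtained by orthonormalizing the normal parts of the coordinate fields of $D$. Let $A^a$ be the shape operator of $\nu_a$, and $H^a=\tr A^a$. At the product metric and $\phi=0$, the linearization of $\phi\mapsto(H^a)$ is $\pm\Delta_Z$. By the implicit function theorem, we can choose $\phi\to0$ smoothly so that every $H^a$ is \emph{constant}. The induced metric on $\Sigma$ tends to that of $Z$. The operators $A^a$, the normal connection forms $\theta_{ab}$, and the curvatures of the planes spanned by a tangent and a normal vector all tend to zero. Below, $\nabla$ is the connection of $\Sigma$, and $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\Sigma)$.

\emph{Step 2.} An endomorphism $B$ of $T\Sigma$ acts on forms by $B\omega=\sum B_{il}\,e^i\wedge\iota_{e_l}\omega$. Let $\{\xi_\mu\}$ be an orthonormal basis of $\Lambda^2T\Sigma$, acting by infinitesimal rotations. Put
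$$Q(\omega)=\sum\Rm(\xi_\mu,\xi_{\mu'})\la\xi_\mu\omega,\xi_{\mu'}\omega\ra,\qquad\mathcal E(\omega)=\int_\Sigma|\nabla\omega|^2+Q(\omega),$$
where $\Rm$ is the ambient curvature operator. As $\Rm>0$ and $0<p<z$, the form $\mathcal E$ is positive definite on the space $\mathcal H\ne0$ of harmonic $p$-forms on $\Sigma$. Choose $\omega\in\mathcal H$ which maximizes $\mathcal E$ subject to $\|\omega\|=1$. Set
$$\varepsilon=\mathcal E(\omega)^{1/2}>0,\qquad\alpha^a=A^a\omega,\qquad\delta=\varepsilon+\sum_a(\|\alpha^a\|+|H^a|).$$
The curvature operator of $\Sigma$ is $\Rm+\sum A^a\wedge A^a$. In an eigenbasis of $A^a$, one checks that $A^a\wedge A^a$ contributes $\la\alpha^a,H^a\omega-\alpha^a\ra$ to the Bochner formula, and that
\begin{align}\label{star}
A^a(*\omega)=*(H^a\omega-\alpha^a).
\end{align}
So the Bochner formula for $\omega$ reads
\begin{align}\label{bochner}
\varepsilon^2+\sum_a(\alpha^a,H^a\omega-\alpha^a)=0.
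\end{align}

\emph{Step 3.} We show that $\alpha^a$ is almost harmonic. The Codazzi equation and the first Bianchi identity give, with signs depending on conventions,
$$d\alpha^a=\sum_je^j\wedge A^a\nabla_j\omega\pm\sum_b\theta_{ab}\wedge\alpha^b\pm\sum_je^j\wedge B^a_j\omega,$$
where $B^a_j=\sum_\mu\Rm(\xi_\mu,e_j\wedge\nu_a)\xi_\mu$. Let $\{\eta_I\}$ be an orthonormal basis of $p$-forms at a point, and put $\zeta_I=\sum_\mu\la\xi_\mu\omega,\eta_I\ra\xi_\mu$. Then $Q(\omega)=\sum_I\Rm(\zeta_I,\zeta_I)$. By the Cauchy--Schwarz inequality for the positive form $\Rm$,
$$|B_j^a\omega|^2=\sum_I\Rm(\zeta_I,e_j\wedge\nu_a)^2\le\Rm(e_j\wedge\nu_a,e_j\wedge\nu_a)\,Q(\omega)=o(1)\,Q(\omega).$$
Hence $\|d\alpha^a\|=o(\delta)$. We apply the same argument to $*\omega$, for which $\mathcal E(*\omega)=\varepsilon^2$. By (\ref{star}) and $d^*(H^a\omega)=0$, it gives $\|d^*\alpha^a\|=o(\delta)$. The metrics on $\Sigma$ converge and $\dim\mathcal H$ is fixed, so the first positive eigenvalue of the Hodge Laplacian is bounded away from zero. Thus $\alpha^a$ lies within $L^2$-distance $o(\delta)$ of $\mathcal H$.

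\emph{Step 4.} We compute the harmonic part of $\alpha^a$. Let $\eta\in\mathcal H$ with $\|\eta\|=1$. Define a symmetric tensor $K$ by $\la K,B\ra=\la B\omega,\eta\ra$ for all symmetric $B$. Then $\tr K=p\la\omega,\eta\ra$. Elliptic estimates bound $|\omega|$ and $|\eta|$ uniformly, and $\|\nabla\eta\|\le\varepsilon$ by the choice of $\omega$. So $\|\nabla K\|\le C\varepsilon$.

Since $Z$ is irreducible, it has no nonzero parallel traceless symmetric $2$-tensor. So traceless symmetric $2$-tensors satisfy a Poincar\'e inequality, which holds uniformly for nearby metrics. Hence the traceless part of $K$ has $L^2$-norm at most $C\varepsilon$. As $A^a\to0$, we get
$$(\alpha^a,\eta)=(A^a,K)=\frac pzH^a(\omega,\eta)+o(\varepsilon).$$
Together with Step 3, this shows $\|\alpha^a-\frac pzH^a\omega\|=o(\delta)$. In particular, $\delta\le C(\varepsilon+\sum|H^a|)$. Now (\ref{bochner}) becomes
$$\varepsilon^2+\frac{p(z-p)}{z^2}\sum_a(H^a)^2=o\Big(\varepsilon^2+\sum_a(H^a)^2\Big).$$
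This contradicts $\varepsilon>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
The universal cover of a complete gradient shrinking soliton with $\Rm\ge0$ is a product of a Euclidean space and irreducible compact symmetric spaces \cite{MW} (see also \cite[Theorem 3.1]{LN}). Let $Z$ be one of these factors for an asymptotic shrinker of $(M,g(t))$, and let $D$ be a small ball in the product of the other factors. The convergence to the shrinker provides local diffeomorphisms $Z\times D\to M$. They pull back the rescaled metrics to metrics with $\Rm>0$ which converge to the product metric.

By Proposition \ref{local}, $Z$ is a real cohomology sphere. By Wolf \cite[Theorem 1]{Wo}, a simply connected symmetric space with this property is a round sphere or $SU(3)/SO(3)$. The universal cover of $M$ is diffeomorphic to $\Sp^n$ or $\R^n$, by \cite{BW} and the Gromoll--Meyer theorem. The maps $Z\times D\to M$ lift to it, so $TZ$ is stably trivial. But $SU(3)/SO(3)$ is not spin. Hence $Z$ is a round sphere.
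\end{proof}

\subsection{Further remarks}

The solitons of \cite{CLL} are indexed by the Ricci eigenvalues at the tip. Outside the cylindrical class, these eigenvalues do not determine the soliton. To see this, take $k\ge2$, $m_1=\dots=m_k$, $|b_i|=1$ and $\la b_i,b_j\ra=-s$ for $i\ne j$, where $0<s<\frac1{k-1}$. The permutations of the indices $1,\dots,k$ act by isometries at every stage of our construction. So $\Ric(o)$ is a multiple of the metric for every $s$, as it is on the Bryant soliton.

We have not proved that the data $(m_i,b_i)$ determine the solution. Nor have we found all $k$ for which $\R^k$ times a given product of $l$ spheres occurs. For a multiply warped product over a $k$-dimensional base, the planes in $V_i\wedge V_j$ have curvature $-\la\nabla u_i,\nabla u_j\ra/(u_iu_j)$. So positive curvature forces $l\le k+1$, and Theorem \ref{compact} attains this bound. We conjecture that $l\le k+1$ holds for every $\kappa$-solution with positive curvature operator, and that $l\le k$ in the noncompact case.

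\end{document}
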